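\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}

\title{Baker's Technique Without Excluded Minors:\\
Fat Minors, Induced Minors, and Approximation Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baker's technique reduces optimization problems on a minor-free graph to graphs of bounded treewidth by deleting or duplicating each vertex with small probability. The metric counterparts of minor-free graphs are the graphs that exclude a \emph{fat} minor. They need not be quasi-isometric to minor-free graphs, so the technique cannot simply be transferred to them.

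We prove a Baker-type decomposition theorem for these graphs, with balls of bounded radius in the role of vertices. If $G$ excludes a fixed \emph{induced} minor, then one can delete each vertex with probability at most $\eps$ so that the rest has a tree decomposition in which each bag is covered by $\mathrm{poly}(1/\eps)$ balls of radius $45$. If an $n$-vertex graph only excludes a fixed $d$-fat minor, the same holds with $\mathrm{poly}(2^{\log^* n}/\eps)$ balls of radius $45d$. Neither result assumes anything about degrees or density.

As a consequence, we obtain efficient bicriteria approximation schemes for weighted distance-$r$ independent set and weighted distance-$r$ dominating set in all graphs that exclude a fixed $d$-fat minor. The weight is within a factor $1\pm\eps$ of the optimum, and the distance constraint is relaxed by $\eps r+O(d)$. Some additive relaxation is necessary unless $\mathrm{P}=\mathrm{NP}$.
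\end{abstract}

\section{Introduction}

Many approximation schemes begin by giving up a small part of the input in exchange for structure. Baker~\cite{Bak94} observed that deleting every $k$-th breadth-first layer of a planar graph leaves a graph on which dynamic programming is efficient. The idea extends to all minor-free graphs~\cite{Gro03,DDO04}, and Dvo\v{r}\'ak isolated the properties behind it in the notions of \emph{fractional fragility}~\cite{Dvo16}, \emph{thin overlays}~\cite{Dvo18}, and the \emph{Baker game}~\cite{Dvo20}. Metric versions, which handle constraints at large distances, are known for planar graphs~\cite{FKS19} and minor-free graphs~\cite{FL21,FL22}.

For problems about distances, excluding a minor is a needlessly rigid assumption. One large clique violates it and hardly affects the metric. Coarse graph theory~\cite{GP25} offers a more robust notion. A \emph{$d$-fat model} of $K_t$ in a graph $G$ consists of connected vertex sets $B_i$ and $B_e$, indexed by the vertices and edges of $K_t$, such that $B_i$ meets $B_e$ whenever $i\in e$, and every other two of the sets are at distance at least $d$. If there is no such model, then $G$ \emph{excludes $K_t$ as a $d$-fat minor}. Every graph that excludes a $t$-vertex induced minor excludes $K_t$ as a $3$-fat minor. This covers string graphs and, more generally, intersection graphs of connected subgraphs of a minor-free graph.

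Georgakopoulos and Papasoglu~\cite{GP25} conjectured that fat-minor-free graphs are quasi-isometric to minor-free graphs. This is true for string graphs~\cite{Dav25,CCTZ25}. In general it is false~\cite{DHIM24}, even if a larger minor may be excluded~\cite{AD25}. Bonnet, Le, Pilipczuk, and Pilipczuk~\cite{BLPP26} and Filtser, Le, M\"ahlmann, Pilipczuk, and Pilipczuk~\cite{FLMPP26} therefore raised the problem of determining which structural and algorithmic consequences of the conjecture survive. Positive answers are known for balanced separators~\cite{BLPP26,DRSW26}, flatness~\cite{FLMPP26}, and asymptotic and Assouad--Nagata dimension~\cite{HIMW26,Had26}. These results do not directly yield Baker's technique. Recursive separation produces decompositions of logarithmic depth. Dimension bounds produce pieces of small diameter, but such a piece may be a large grid with an apex vertex.

\begin{question}\label{q:main}
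Does Baker's technique extend to graphs that exclude a fat minor, or at least to graphs that exclude an induced minor?
\end{question}

We answer Question~\ref{q:main} in the affirmative. All graphs in this paper are finite and unweighted, $n\ge2$ is the number of vertices, and $t\ge 2$. We write $\dist$ for the distance in $G$ and $N^R[S]$ for the set of vertices within distance $R$ of $S$. For $v\in W\subseteq V(G)$, we write $B_W(v,r)$ for the ball of radius $r$ around $v$ in the induced subgraph $G[W]$. An \emph{$r$-cover} of $W$ is a family of nonempty subsets of $W$ such that every ball $B_W(v,r)$ is contained in one of them.

\begin{definition}\label{def:hierarchy}
An \emph{$(R,r)$-ball hierarchy} of a set $U\subseteq V(G)$ is a finite rooted forest in which every node $\eta$ has a \emph{domain} $D_\eta\subseteq U$, a \emph{center} $z_\eta\in V(G)$, and a \emph{cluster} $C_\eta=D_\eta\cap N^R[z_\eta]$, such that:
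\begin{itemize}
\item \textnormal{[Roots.]} The domains of the roots form an $r$-cover of $U$.
\item \textnormal{[Children.]} The domains of the children of $\eta$ form an $r$-cover of $D_\eta\setminus C_\eta$.
\end{itemize}
Its \emph{height} is the largest number of nodes on a root-to-leaf path. The \emph{multiplicity} $\mult(v)$ of a vertex $v$ is the number of nodes whose cluster contains $v$. A ball hierarchy of $G$ is one of $V(G)$.
\end{definition}

If $R=0$, $r=1$, and all multiplicities are one, this is essentially a treedepth decomposition. Definition~\ref{def:hierarchy} removes a ball at a time instead of a vertex, and it lets the subproblems overlap, as the strips in Baker's technique do.

\begin{theorem}\label{thm:fat}
Let $G$ exclude $K_t$ as a $d$-fat minor, let $r\ge1$ be an integer, and let $\eps\in(0,1)$. Then $G$ has a random $(45d,r)$-ball hierarchy of height at most
\[
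k=\bigl(\lceil r/d\rceil\cdot 2^{\log^* n}/\eps\bigr)^{2^{O(t)}}
\]
such that $\mathbb{E}[\mult(v)]\le 1+\eps$ for every vertex $v$. It can be sampled in expected time $\mathrm{poly}(n,k)$.
\end{theorem}

\begin{theorem}\label{thm:induced}
Let $G$ exclude a $t$-vertex graph as an induced minor, let $r\ge1$ be an integer, and let $\eps\in(0,1)$. Then $G$ has a random $(45,r)$-ball hierarchy of height $O_t\bigl((r/\eps)^{5\cdot 2^t}\bigr)$ such that $\mathbb{E}[\mult(v)]\le 1+\eps$ for every vertex $v$.
\end{theorem}

\noindent\textbf{Remark.}
The radius of the balls depends on none of $t$, $r$, and $\eps$. This is what separates the two theorems from low-diameter decompositions, whose radius grows with $r/\eps$. We do not know whether the factor $2^{\log^* n}$ in Theorem~\ref{thm:fat} is necessary. It does not affect the polynomial running time of our algorithms.

\paragraph{Techniques.}
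We maintain a stack of at most $t$ connected sets, called \emph{anchors}, that are far from each other and from the current domain. Each vertex under consideration carries a small connected \emph{probe} that approaches every anchor to one fixed distance. When there are $t$ anchors, many distant probes would form a fat model of $K_t$, so a small set of vertices comes close to all probes. We add the relevant part of this set to the last anchor. Each probe that has not been dealt with then needs a strictly shorter path to reach that anchor, which bounds the number of repetitions. We phrase the argument as a game in the spirit of the Baker game~\cite{Dvo20} and the splitter game~\cite{GKS17}. A related way of assembling fat models appears in~\cite{DRSW26}.

To create an anchor, we need to split the domain into pieces of small diameter. The short paths must stay near the domain, since otherwise they could run into earlier anchors. For induced minors, this follows by applying the known dimension bound to an induced subgraph. Excluding a fat minor is not a hereditary property, so that argument is unavailable in general. Instead we use iterated chopping, as Klein, Plotkin, and Rao~\cite{KPR93} do, and choose where to chop with the recursion that Bun, Nissim, Stemmer, and Vadhan~\cite{BNSV15} use for the private interior point problem. This is the source of the $\log^* n$.

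\subsection{Packing and Covering Problems}

A vertex set is \emph{$r$-independent} if its members are at pairwise distance more than $r$. It is \emph{$r$-dominating} if every vertex is within distance $r$ of it. Fox-Epstein, Klein, and Schild~\cite{FKS19} gave bicriteria approximation schemes for the corresponding weighted problems in planar graphs, and Filtser and Le~\cite{FL21,FL22} extended them to minor-free graphs. Even where a quasi-isometry to a minor-free graph exists, applying these algorithms through it distorts $r$ by a constant factor. We obtain the following.

\begin{theorem}\label{thm:ptas}
Fix $t$. There is a randomized algorithm that is given integers $d,r\ge1$, a number $\eps\in(0,1)$, and a graph with nonnegative vertex weights that excludes $K_t$ as a $d$-fat minor. With $\sigma=\eps r+92d$, it computes in expected time $2^{\mathrm{poly}(1/\eps)}\cdot n^{O(1)}$:
\begin{itemize}
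\item an $(r-\sigma)$-independent set whose expected weight is at least $1-\eps$ times the maximum weight of an $r$-independent set;
\item an $(r+\sigma)$-dominating set whose expected weight is at most $1+\eps$ times the minimum weight of an $r$-dominating set.
\end{itemize}
\end{theorem}

For induced-minor-free graphs we may take $d=3$, so $\sigma=\eps r+O(1)$. The additive term cannot be dropped from Theorem~\ref{thm:ptas}. Adding a universal vertex to any graph produces a graph with no $3$-fat $K_2$, so the case $r=1$ without relaxation contains the general independent set problem.

\subsection{Other Applications}

Minor-free classes are fractionally treewidth-fragile~\cite{DDO04} and even fractionally treedepth-fragile~\cite{DS20}: one can delete each vertex with probability at most $\eps$ and leave a graph of bounded treedepth. Ball hierarchies give the coarse version of this statement.

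\begin{theorem}\label{thm:fragile}
Let $G$ exclude $K_t$ as a $d$-fat minor and let $\eps\in(0,1)$. Put $R=45d$. For some $k=(2^{\log^* n}/\eps)^{2^{O(t)}}$, there is a random set $X$ with $\Pr[v\in X]\le\eps$ for all $v$, such that $G-X$ has a partition whose parts each lie in a ball of $G$ of radius $R$ and whose quotient has treedepth at most $k$. In particular, $G-X$ has a tree decomposition in which each bag is covered by $k$ such balls.

If $G$ excludes a $t$-vertex induced minor, the same holds with $R=45$ and $k=O_t(\eps^{-5\cdot2^t})$.
\end{theorem}

\paragraph{Organization.}
Section~\ref{sec:reduction} derives Theorem~\ref{thm:ptas} from Theorem~\ref{thm:fat}. Section~\ref{sec:split} constructs the partitions used to split a domain. Section~\ref{sec:game} turns them into ball hierarchies and proves Theorems~\ref{thm:fat} and~\ref{thm:induced}. Section~\ref{sec:other} proves Theorem~\ref{thm:fragile}.

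\section{Reduction to Ball Hierarchies}\label{sec:reduction}

Fix an $(R,r)$-ball hierarchy of $G$. A \emph{copy} of a vertex $v$ is a pair $(v,\eta)$ with $v\in C_\eta$. A node counts as its own ancestor, and the ancestors of a copy are those of its node.

\begin{lemma}\label{lem:home}
Every vertex of $D_\eta$ has a copy in the subtree of $\eta$. Moreover, every vertex $v$ has a \emph{home} copy with the following property. For each path $P$ of length at most $r$ starting at $v$, some ancestor $\eta$ of the home copy satisfies $V(P)\subseteq D_\eta$ and $V(P)\cap C_\eta\ne\varnothing$.
\end{lemma}

\begin{proof}
Start at a node whose domain contains $v$. While the current node $\eta$ has $v\notin C_\eta$, move to a child whose domain contains $B_{D_\eta\setminus C_\eta}(v,r)$. This descent ends at a copy of $v$, which proves the first statement.

The home copy is the one reached from a root whose domain contains $N^r[v]$. That domain contains $P$. If $P$ lies in the current domain and avoids the current cluster, then it lies in the next domain. Since $P$ meets the last cluster at $v$, the first node of the descent whose cluster meets $P$ is as required.
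\end{proof}

\subsection{Algorithm}

Let $\delta=\max\{d,\lceil\eps r/92\rceil\}$. Then $92\delta\le\sigma$ and $r/\delta\le 92/\eps$, and $G$ excludes $K_t$ as a $\delta$-fat minor. Sample a $(45\delta,r)$-ball hierarchy from Theorem~\ref{thm:fat}. Its height is at most $k=(2^{\log^* n}/\eps)^{2^{O(t)}}$. Put $\ell(v,\eta)=\lceil\dist(v,z_\eta)/\delta\rceil$. For copies $\hat u$ of $u$ and $\hat v$ of $v$, define
\[
\mu(\hat u,\hat v)=\min\{\ell(u,\eta)+\ell(v,\eta):\eta\text{ is a common ancestor of }\hat u\text{ and }\hat v\},
\]
where the minimum of the empty set is $\infty$. Each copy inherits the weight of its vertex. We solve the following two problems exactly and return the underlying vertex sets.
\begin{enumerate}
\item[(P)] Among the copies of vertices of multiplicity one, find a heaviest set in which every two members have $\mu>r/\delta$.
\item[(C)] Find a lightest set of copies such that every home copy $\hat u$ has $\mu(\hat u,\hat v)\le r/\delta+92$ for some chosen $\hat v$.
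\end{enumerate}

Both are solved by dynamic programming on the forest. Truncate all values of $\ell$ at $L=\lfloor r/\delta\rfloor+93$, which changes none of the constraints. At a node $\eta$, we merge the subtrees of its children and the copies at $\eta$ one at a time. For copies on different sides of a merge, the common ancestors are exactly the ancestors of $\eta$.

For (P), the state of a partial solution records, for each ancestor $\xi$ of $\eta$, the least value $\ell(v,\xi)$ of a chosen copy, or $L$ if none is chosen. Two states can be merged when their sum exceeds $r/\delta$ in every coordinate. The result is their coordinatewise minimum.

For (C), we assign a value $x_\xi\in\{0,\dots,L\}$ to every node $\xi$. If $x_\xi<L$, then $\xi$ must be \emph{witnessed} by a chosen copy in its subtree with $\ell(v,\xi)\le x_\xi$. The home copy of each vertex $u$ must have an ancestor $\xi$ with $\ell(u,\xi)+x_\xi\le r/\delta+92$. A set is feasible for (C) exactly when such values exist. The state at $\eta$ records the values at the ancestors of $\eta$ and which of them have been witnessed so far.

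\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
The triangle inequality gives
\begin{equation}\label{eq:lower}
\delta\cdot\mu(\hat u,\hat v)\ge\dist(u,v)\qquad\text{for all copies }\hat u,\hat v.
\end{equation}
Suppose $\dist(u,v)\le r$, and let $\hat u$ be the home copy of $u$. Apply Lemma~\ref{lem:home} to a shortest path from $u$ to $v$. We get a common ancestor $\eta$ of $\hat u$ and some copy $\hat v$ of $v$ such that the path comes within $45\delta$ of $z_\eta$. Rounding adds at most $2\delta$, so for this pair
\begin{equation}\label{eq:upper}
\delta\cdot\mu(\hat u,\hat v)\le\dist(u,v)+92\delta.
\end{equation}

Since $\mult(v)\ge1$, we have $\Pr[\mult(v)\ne1]\le\eps$. By~\eqref{eq:lower}, the vertices of multiplicity one in an optimal $r$-independent set are feasible for (P). In expectation they carry at least a $1-\eps$ fraction of its weight. By~\eqref{eq:upper}, every solution of (P) is $(r-92\delta)$-independent.

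By~\eqref{eq:upper}, the set of all copies of an optimal $r$-dominating set is feasible for (C). Its expected weight is at most $1+\eps$ times the optimum. By~\eqref{eq:lower}, every solution of (C) is $(r+92\delta)$-dominating.

The dynamic programs take $L^{O(k)}$ time per node and per copy. We have $k\log L\le AB\le A^2+B^2$, where $A=(2/\eps)^{2^{O(t)}}$ and $B=(2^{\log^* n})^{2^{O(t)}}$. For fixed $t$ we have $B^2=o(\log n)$, so the expected running time is $2^{\mathrm{poly}(1/\eps)}\cdot n^{O(1)}$.
\end{proof}

\section{Splitting Fat-Minor-Free Graphs}\label{sec:split}

We work with $3$-fat minors and return to general $d$ in Section~\ref{ss:final}. The goal of this section is the following property.

\begin{definition}\label{def:split}
Let $\beta$ be a positive integer. A graph $G$ is \emph{$\beta$-splittable} if for every $U\subseteq V(G)$ and every integer $s\ge1$ there is a partition of $U$ such that:
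\begin{itemize}
\item \textnormal{[Sparsity.]} Every ball $B_U(v,s)$ meets at most $\beta$ parts.
\item \textnormal{[Diameter.]} Every two vertices of a part are joined by a path of length at most $\beta s$ inside $N^{18}[U]$.
\end{itemize}
\end{definition}

For induced minors we use a known theorem. It says that the class of graphs excluding a fixed fat minor has finite Assouad--Nagata dimension; see also~\cite{HIMW26}.

\begin{theorem}[{\cite[Theorem~1]{Had26}}]\label{thm:AN}
For every $t$ there are constants $c$ and $C$ with the following property. For every $x\ge1$, the vertex set of any graph that excludes $K_t$ as a $3$-fat minor is covered by $c$ families of sets, such that vertices in the same set are at distance at most $Cx$, and distinct sets of the same family are at distance more than $x$.
\end{theorem}

\begin{corollary}\label{cor:induced-split}
If $G$ excludes a $t$-vertex graph $F$ as an induced minor, then $G$ excludes $K_t$ as a $3$-fat minor and is $O_t(1)$-splittable.
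\end{corollary}

\begin{proof}
Suppose we are given a $3$-fat model of $K_t$. For each edge $ij$ of $F$, take a minimal path from $B_i$ to $B_j$ inside $B_{ij}$ and add its interior to $B_i$. The resulting sets form an induced minor model of $F$. Hence every induced subgraph $G[U]$ excludes $K_t$ as a $3$-fat minor. Apply Theorem~\ref{thm:AN} to $G[U]$ with $x=2s$, and shrink the sets to a partition. A ball $B_U(v,s)$ meets at most one set of each family.
\end{proof}

The rest of this section proves the following lemma, which does not use Theorem~\ref{thm:AN}.

\begin{lemma}\label{lem:fat-split}
If $G$ excludes $K_t$ as a $3$-fat minor, then $G$ is $2^{O(t\log^* n)}$-splittable. The partitions can be computed in polynomial time.
\end{lemma}

\subsection{Anchors and probes}

A sequence of \emph{anchors} is a sequence of connected vertex sets at pairwise distance at least $18$.

\begin{lemma}\label{lem:probes}
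Let $G$ exclude $K_t$ as a $3$-fat minor, and let $Z_1,\dots,Z_t$ be anchors. A family of connected sets has fewer than $\binom t2$ members if either
\begin{enumerate}
\item[(a)] each is at distance exactly $9$ from every anchor, and they are at pairwise distance at least $9$; or
\item[(b)] each is at distance exactly $18$ from every anchor, and they are at pairwise distance at least $27$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise we can assign distinct members $S_e$ to the edges $e$ of $K_t$. Let $B_i=N^6[Z_i]$. Let $B_e$ consist of $S_e$ and, for both $i\in e$, the first three edges of a shortest path from $S_e$ to $Z_i$. These sets are connected, and $B_e$ meets $B_i$ when $i\in e$.

Distinct sets $B_i$ are at distance at least $18-12=6$, and distinct sets $B_e$ are at distance at least $9-6=3$. Now let $l\notin e$. Each vertex of $B_e\setminus S_e$ is within distance $9$ of an anchor other than $Z_l$. So all of $B_e$ is at distance at least $9$ from $Z_l$, and hence at least $3$ from $B_l$. We have found a $3$-fat model of $K_t$, a contradiction.

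(b) Extend each member by the first nine edges of a shortest path to each anchor. Every added vertex is within distance $9$ of the member, so it is at distance at least $9$ from all anchors. The extended sets satisfy~(a).
\end{proof}

\subsection{Choosing thresholds}

Two nondecreasing sequences $a$ and $a'$ of the same length \emph{interlace} if $a_i\le a'_{i+1}$ and $a'_i\le a_{i+1}$ whenever these terms exist. The next lemma is a deterministic form of the recursion in~\cite{BNSV15}.

\begin{lemma}\label{lem:interior}
For every $N\ge2$ there are positive integers $\ell,q=2^{O(\log^* N)}$ and a polynomial-time computable function $\theta$ with the following properties. It maps each nondecreasing sequence $a\in\{1,\dots,N\}^\ell$ to an integer with $a_1\le\theta(a)\le a_\ell$, and it takes at most $q$ values on any set of pairwise interlacing sequences.
\end{lemma}

\begin{proof}
If $N\le3$, take $\ell=1$, $q=3$, and $\theta(a)=a_1$. Otherwise let $h=\lceil\log_2N\rceil$, so that $h+1<N$. Let $\ell',q',\theta'$ be given by induction for the range $\{0,\dots,h\}$. We take $\ell=2\ell'+1$ and $q=3q'$. The recursion has depth $O(\log^* N)$.

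Index a sequence as $a_{-\ell'},\dots,a_{\ell'}$, and regard its terms as leaves of a complete binary tree of height $h$. For $1\le i\le\ell'$, let $b_i$ be the height of the lowest common ancestor of $a_{-i}$ and $a_i$. The sequence $b$ is nondecreasing. Let $g=\theta'(b)$, and let $\xi$ be the ancestor of $a_0$ of height $g$.

Call the first and last leaves below $\xi$ \emph{special}, as well as the last leaf below its left child if it has one. Some special leaf lies in $[a_{-\ell'},a_{\ell'}]$. Indeed, if $g=b_{\ell'}$, then $\xi$ is the lowest common ancestor of the two ends of this interval. If $g<b_{\ell'}$, then the interval contains both $a_0$ and a leaf that is not below $\xi$. Let $\theta(a)$ be the first special leaf in the interval.

Suppose $a$ and $a'$ interlace. Then $[a'_{-i},a'_i]\subseteq[a_{-i-1},a_{i+1}]$ for $0\le i<\ell'$, and symmetrically, so $b$ and $b'$ interlace. Hence $g$ takes at most $q'$ values on a pairwise interlacing set. Furthermore, $g\ge b_1$ implies that all of $[a_{-1},a_1]$ is below $\xi$, and this interval contains $a'_0$. So within the set, $g$ determines $\xi$. Each $\xi$ has at most three special leaves.
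\end{proof}

\subsection{Construction}

Fix $U$ and $s$. Take $\ell,q,\theta$ from Lemma~\ref{lem:interior} with $N=n$, and put $w_j=2s(1+j(\ell-1))$. We refine the trivial partition of $U$ in $t$ rounds. After $j$ rounds, each part is either \emph{finished} or has its own anchors $Z_1,\dots,Z_j$. For an unfinished part $P$, let $W$ be the set of vertices of $U$ at distance at least $18$ from all of its anchors. For $v\in P$, let $S_v=B_W(v,w_j)$. We maintain the following, which is trivial for $j=0$.

\begin{invariant}\label{inv:split}
For every $v\in P$, we have $B_U(v,2s)\subseteq W$, and $S_v$ is at distance exactly $18$ from each of $Z_1,\dots,Z_j$.
\end{invariant}

To refine an unfinished part $P$ after $j<t$ rounds, do the following in each component $K$ of $G[W]$.
\begin{enumerate}
\item Order the vertices of $K$ as $x_1,x_2,\dots$ so that every prefix $A_m=\{x_1,\dots,x_m\}$ is connected. For $u\in V(K)$, let $\tau(u)$ be the least $m$ with $\dist(u,A_m)\le18$.
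\item For $v\in P\cap V(K)$, form the nondecreasing sequence $a(v)$ given by
\[
a_i(v)=\min\{\tau(u):u\in B_W(v,\,w_j+2s(\ell-i))\},\qquad 1\le i\le\ell.
\]
\item Partition $P\cap V(K)$ according to the value $m=\theta(a(v))$. The part with $m=1$ is finished. A part with $m\ge2$ inherits the anchors of $P$ and receives the new anchor $Z_{j+1}=A_m$.
\end{enumerate}
Since $A_m\subseteq W$, the new anchor is at distance at least $18$ from the earlier ones.

After $t$ rounds, we split each unfinished part $P$ once more. Choose a maximal set $M\subseteq P$ such that the sets $S_u$ with $u\in M$ are at pairwise distance at least $27$. Assign each $v\in P$ to some $u\in M$ with $\dist(S_v,S_u)<27$, and partition $P$ accordingly.

\subsection{Analysis}

\begin{claim}
Each round preserves Invariant~\ref{inv:split}.
\end{claim}

\begin{proof}
Consider a vertex $v$ with $m=\theta(a(v))\ge2$. Let $W'$ and $S'_v=B_{W'}(v,w_{j+1})$ be its new sets. Since $m\le a_\ell(v)$, every $u\in S_v$ has $\tau(u)\ge m$. Thus $\dist(u,A_{m-1})\ge19$. The vertex $x_m$ has a neighbor in $A_{m-1}$, so $\dist(u,A_m)\ge18$. Therefore
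\[
B_U(v,2s)\subseteq S_v\subseteq S'_v\subseteq W',
\]
and $S'_v$ is at distance exactly $18$ from each earlier anchor.

Since $m\ge a_1(v)$, some path of length at most $w_{j+1}$ in $G[W]$ leads from $v$ to a vertex within distance $18$ of $A_m$. The first such vertex on the path is at distance exactly $18$ from $A_m$, and the path up to it lies in $W'$. So this vertex belongs to $S'_v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fat-split}]
\emph{Sparsity.} Let $B$ be a ball of radius $s$ in $G[U]$, and let $P$ be an unfinished part. By Invariant~\ref{inv:split}, any two vertices $u,v\in P\cap B$ are at distance at most $2s$ in $G[W]$. So they lie in the same component, and $a(u)$ and $a(v)$ interlace. Hence a round splits $P\cap B$ into at most $q$ sets. In the last step, $|M|<\binom t2$ by Lemma~\ref{lem:probes}(b). Thus $B$ meets at most $t^2q^t$ parts.

\emph{Diameter.} Each vertex of a finished part is within distance $w_t$ in $G[U]$ of a vertex $u$ with $\dist(u,x_1)\le18$. So it is joined to $x_1$ by a path of length at most $w_t+18$ inside $N^{18}[U]$. A vertex assigned to $u\in M$ in the last step is joined to $u$ by a path of length at most $2w_t+27$ inside $N^{18}[U]$. As $w_t\le2st\ell$, any two vertices of a part are joined inside $N^{18}[U]$ by a path of length at most $(8t\ell+54)s$.

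We may therefore take $\beta=\max\{t^2q^t,\,8t\ell+54\}=2^{O(t\log^* n)}$.
\end{proof}

\section{Ball Hierarchies from Splittability}\label{sec:game}

In this section we prove the following lemma and deduce the two main theorems from it.

\begin{lemma}\label{lem:main}
Let $G$ be $\beta$-splittable and exclude $K_t$ as a $3$-fat minor. Let $r\ge1$ be an integer, let $\eps\in(0,1)$, and put $\Lambda=12\beta^2rt\lceil2/\eps\rceil$. Then $G$ has a random $(45,r)$-ball hierarchy of height at most $\Lambda^{5\cdot2^t}$ such that $\mathbb{E}[\mult(v)]\le1+\eps$ for every vertex $v$.
\end{lemma}

Put $\kappa=12\beta^2r$. We first turn the partitions into random covers with little overlap, using a random radius as in~\cite{CKR05}.

\begin{lemma}\label{lem:cover}
For every $U\subseteq V(G)$ and every integer $p\ge1$, there is a random $r$-cover of $U$ in which each vertex lies in at most $1+1/p$ members in expectation, and any two vertices of a member are joined by a path of length at most $\kappa p$ inside $N^{18}[U]$.
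\end{lemma}

\begin{proof}
Take the partition from Definition~\ref{def:split} with $s=2r+2\beta rp$, and order its parts arbitrarily. In this proof, distances are measured in $G[U]$. Choose $x$ uniformly among the $2\beta rp$ integers $r,\dots,r+2\beta rp-1$. Label each vertex by the first part within distance $x$ of it. For each label $P$ that occurs, the cover has one member, consisting of the vertices within distance $r$ of a vertex labeled $P$. This is an $r$-cover. The member for $P$ lies within distance $x+r\le s$ of $P$, so the required paths exist with length at most $(\beta+2)s\le\kappa p$.

The number of members containing $v$ is the number of labels in $B_U(v,r)$. Let $P^*$ be the first part within distance $x-r$ of $v$. Every other label $P$ in this ball precedes $P^*$, so its distance from $v$ lies in $(x-r,x+r]$. At most $\beta$ parts are within distance $s$ of $v$, and each satisfies this condition for at most $2r$ values of $x$. The expected number of labels is therefore at most $1+1/p$.
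\end{proof}

\paragraph{The game.}
It suffices to follow one branch of the hierarchy at a time, so we describe the construction as a game against an adversary. The \emph{position} is a set $U$, initially $V(G)$. We have two kinds of moves.
\begin{itemize}
\item $\textsc{Remove}(z)$, for any $z\in V(G)$, replaces $U$ by $U\setminus N^{45}[z]$.
\item $\textsc{Split}(p)$, for an integer $p\ge1$, has \emph{cost} $1/p$. The adversary replaces $U$ by a nonempty subset in which any two vertices are joined by a path of length at most $\kappa p$ inside $N^{18}[U]$.
\end{itemize}
The game ends as soon as $U$ is empty.

\begin{lemma}\label{lem:game}
There is a strategy that always ends the game with at most $\Lambda^{5\cdot2^t}$ moves of each kind and with total cost at most $\eps/2$.
\end{lemma}

\subsection{Construction}

For $0\le j<t$, define
\[
p_{j+1}=t\lceil2/\eps\rceil\cdot\Lambda^{2^j-1}
\qquad\text{and}\qquad
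\Delta_{j+1}=\kappa p_{j+1}=\Lambda^{2^j}.
\]
Write $\Pi_j=\Delta_1\cdots\Delta_j=\Lambda^{2^j-1}$ for $0\le j\le t$.

The strategy is a recursive procedure \textsc{Hit}. A call at \emph{level} $j\in\{0,\dots,t\}$ receives anchors $Z_1,\dots,Z_j$, a subset $A$ of the current position, and a \emph{probe} $S_v$ for each $v\in A$.

\begin{invariant}\label{inv:hit}
At the start of a call at level $j$:
\begin{enumerate}
\item[(i)] The sets $Z_1,\dots,Z_j$ are connected, at pairwise distance at least $18$, and at distance more than $45$ from the position.
\item[(ii)] Each probe $S_v$ is connected, contains $v$, has at most $1+\Delta_1+\dots+\Delta_j$ vertices, and is at distance exactly $9$ from each of $Z_1,\dots,Z_j$.
\end{enumerate}
\end{invariant}

We say that a set $Y$ \emph{hits} a set $S$ if $\dist(S,Y)<9$. The call makes some moves and returns a set $Y$. Its goal is that $Y$ hits $S_v$ for every $v\in A$ that is still in the position.

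At level $t$, the call makes no move. It chooses a maximal family of probes at pairwise distance at least $9$ and returns their union. At level $j<t$, write $\Delta=\Delta_{j+1}$, let $U_0$ be the position at the start of the call, and proceed as follows.

\begin{enumerate}
\item \emph{Start a new anchor.}
Play $\textsc{Split}(p_{j+1})$, and choose a vertex $o$ in the new position. For every $v$ in this position, fix a path $\pi_v$ from $v$ to $o$ of length at most $\Delta$ inside $N^{18}[U_0]$. Set $Z=Y=\{o\}$ and play $\textsc{Remove}(o)$.

\item \emph{Repeat the following three steps $\Delta$ times.}
\begin{enumerate}
\item \emph{Extend the probes.}
Call $v\in A$ \emph{active} if it is in the current position and $Y$ does not hit $S_v$. For each active $v$, let $Q_v$ be the initial segment of $\pi_v$ that ends at its first vertex within distance $9$ of $Z$.

\item \emph{Recurse.}
Call \textsc{Hit} at level $j+1$ with the anchors $Z_1,\dots,Z_j,Z$, the active vertices, and the probes $S_v\cup V(Q_v)$. Let $Y'$ be the set it returns.

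\item \emph{Grow the anchor.}
For each $y\in Y'$ at distance less than $9$ from some path $\pi_v$, choose one such path, and add to $Z$ the vertices of $\pi_v$ and of a shortest path from $y$ to $\pi_v$. Play $\textsc{Remove}(z)$ for every new vertex $z$ of $Z$. Replace $Y$ by $Y\cup Y'\cup Z$.
\end{enumerate}

\item \emph{Return $Y$.}
\end{enumerate}

The full strategy calls \textsc{Hit} at level $0$ with $A=V(G)$ and $S_v=\{v\}$. It then plays $\textsc{Remove}(y)$ for every $y$ in the returned set.

\subsection{Analysis: Correctness}

\begin{claim}\label{clm:invariant}
Every call satisfies Invariant~\ref{inv:hit}.
\end{claim}

\begin{proof}
This is clear at level $0$. Suppose it holds for a call at level $j<t$, and consider a call made in its step~2(b).

The set $Z$ is connected, because every $\pi_v$ ends at $o$. We have played \textsc{Remove} at all of its vertices, so it is at distance more than $45$ from the position. The same holds for the earlier anchors, since the position only shrinks. Each $\pi_v$ lies in $N^{18}[U_0]$, so it is at distance more than $27$ from $Z_1,\dots,Z_j$. Every vertex of $Z$ is within distance $8$ of some $\pi_v$. Hence $Z$ is at distance at least $18$ from the earlier anchors. This proves~(i).

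Let $v$ be active. Since $Z\subseteq Y$, we have $\dist(S_v,Z)\ge9$, and in particular $\dist(v,Z)\ge9$. The distance to $Z$ changes by at most one along an edge, and $\pi_v$ ends in $Z$. So $Q_v$ exists and is at distance exactly $9$ from $Z$. It is at distance more than $27$ from the earlier anchors, and it adds at most $\Delta_{j+1}$ vertices to $S_v$. This proves~(ii).
\end{proof}

\begin{claim}\label{clm:hit}
When a call returns $Y$, this set hits $S_v$ for every $v\in A$ that is still in the position.
\end{claim}

\begin{proof}
We use downward induction on the level. At level $t$, the claim follows from the maximality of the chosen family.

At level $j<t$, suppose that some $v$ is still active after the last repetition. Since $Y$ only grows and the position only shrinks, $v$ was active throughout. Consider any repetition. By induction, $Y'$ hits $S_v\cup V(Q_v)$. It does not hit $S_v$, because $Y'$ is added to $Y$. Thus some $y\in Y'$ is at distance less than $9$ from a vertex $x$ of $Q_v$. Step~2(c) adds $y$ to $Z$, and afterwards $\dist(x,Z)<9\le\dist(v,Z)$. So the segment $Q_v$ defined by the new set $Z$ ends strictly before $x$.

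Each of the $\Delta$ repetitions therefore shortens $Q_v$. But $Q_v$ initially has length less than $\Delta$, since it ends before $o$. This is a contradiction.
\end{proof}

\subsection{Analysis: Cost and number of moves}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
By Claim~\ref{clm:hit}, when the call at level $0$ returns $Y$, every vertex in the position is within distance $8$ of $Y$. So the final removals end the game.

There are at most $\Pi_j$ calls at level $j$, and each call at level $j<t$ splits once. The total cost is at most
\[
\sum_{j=0}^{t-1}\frac{\Pi_j}{p_{j+1}}=\frac{1}{\lceil2/\eps\rceil}\le\frac\eps2,
\]
and there are at most $t\Pi_t$ splits.

Next we bound the size of the returned sets. A probe at level $t$ has at most $2\Delta_t$ vertices. By Lemma~\ref{lem:probes}(a), a call at level $t$ returns at most $y_t=t^2\Delta_t$ vertices. At level $j<t$, each vertex of each $Y'$ contributes at most $\Delta_{j+1}+9\le2\Delta_{j+1}$ vertices to $Y$. So if calls at level $j+1$ return at most $y_{j+1}$ vertices, then
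\[
|Y|\le1+2\Delta_{j+1}^2\,y_{j+1}\le y_j,\qquad\text{where }y_j=3\Delta_{j+1}^2\,y_{j+1}.
\]
Every call thus returns at most $y_0=3^t\Pi_t^2\,t^2\Delta_t$ vertices.

Apart from its recursive calls, a call plays \textsc{Remove} only at vertices of its own set $Y$, and at most once at each. Including the final ones, the number of removals is at most
\[
(t+1)\Pi_t\,y_0=(t+1)t^23^t\cdot\Pi_t^3\Delta_t\le\Lambda^{3+t/2}\cdot\Lambda^{3.5\cdot2^t}\le\Lambda^{5\cdot2^t},
\]
where we used $\Lambda\ge12t$ and $t\ge2$.
\end{proof}

\subsection{Building the hierarchy}\label{ss:final}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Consider a stage of the strategy with position $U$, from which every continuation uses at most $k$ removals and has cost at most $\gamma$. By induction on the largest number of remaining moves, we construct a random $(45,r)$-ball hierarchy of $U$ with height at most $k$ and expected multiplicities at most $e^\gamma$. If $U$ is empty, take the empty forest.

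If the next move is $\textsc{Remove}(z)$, create one root with domain $U$ and center $z$. Below it, attach the hierarchy for the next position $U\setminus N^{45}[z]$. The vertices of the root cluster have multiplicity one, and all other multiplicities are unchanged.

If the next move is $\textsc{Split}(p)$, sample a cover from Lemma~\ref{lem:cover}. Each member is a legal reply of the adversary. Take the disjoint union of the hierarchies obtained for these replies. If a member $U'$ contains $B_U(v,r)$, then $B_{U'}(v,r)=B_U(v,r)$, so the domains of all the roots form an $r$-cover of $U$. The expected multiplicity of a vertex is at most $(1+1/p)e^{\gamma-1/p}\le e^\gamma$.

The lemma follows from Lemma~\ref{lem:game}, since $e^{\eps/2}\le1+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induced}]
Combine Corollary~\ref{cor:induced-split} with Lemma~\ref{lem:main}.
\end{proof}

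\begin{proof}[Proof of Theorem~\ref{thm:fat}]
Let $G^d$ be the graph in which distinct vertices are adjacent when their distance in $G$ is at most $d$. As observed in~\cite{DHIM24}, $G^d$ excludes $K_t$ as a $3$-fat minor: replacing each set $B$ of such a model by $N^{\lfloor d/2\rfloor}[B]$ would give a $d$-fat model in $G$. Lemmas~\ref{lem:fat-split} and~\ref{lem:main} give a random $(45,\lceil r/d\rceil)$-ball hierarchy of $G^d$ with the stated height $k$ and multiplicities.

A ball of radius $45$ in $G^d$ is a ball of radius $45d$ in $G$. A ball of radius $r$ in $G[W]$ is contained in the ball of radius $\lceil r/d\rceil$ in $G^d[W]$ with the same center. So the same forest is a $(45d,r)$-ball hierarchy of $G$.

Each branch of the construction has at most $2k$ moves, and each move takes time $\mathrm{poly}(n,k)$ to compute. By the calculation in the proof of Lemma~\ref{lem:main}, after any fixed number of moves a given vertex lies in at most $1+\eps$ positions in expectation. The expected running time is therefore $\mathrm{poly}(n,k)$.
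\end{proof}

\section{Other Applications}\label{sec:other}

\begin{proof}[Proof of Theorem~\ref{thm:fragile}]
Take a hierarchy with $r=1$ from Theorem~\ref{thm:fat} or Theorem~\ref{thm:induced}. Let $X$ be the set of vertices of multiplicity at least two. Every vertex has a copy, so $\Pr[v\in X]\le\mathbb{E}[\mult(v)]-1\le\eps$. The nonempty sets $C_\eta\setminus X$ partition $V(G)\setminus X$, and each lies in a ball of radius $R$.

Let $uv$ be an edge of $G-X$. By Lemma~\ref{lem:home}, there is a node $\eta$ whose domain contains both ends and whose cluster contains one of them. The unique copy of that end is at $\eta$, and the unique copy of the other is in the subtree of $\eta$. Hence every edge of the quotient joins a node to one of its ancestors, and the quotient has treedepth at most $k$.

For the tree decomposition, let the bag at $\eta$ be the union of the sets $C_\xi\setminus X$ over all ancestors $\xi$ of $\eta$, and join the roots to a new node with an empty bag.
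\end{proof}

\end{document}
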